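\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}

\title{Quantum K-theory of blow-ups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We decompose the big quantum K-ring of the blow-up of a smooth projective variety $X$ along a smooth subvariety $Z$ of codimension $r$ into that of $X$ and $r-1$ copies of that of $Z$. No positivity is assumed. We then show that the $q$-difference module of the blow-up splits with integer coefficients, at all roots of unity simultaneously, although in general it does not split for generic $q$. We also decompose the quantum K-ring of an arbitrary projective bundle.
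\end{abstract}

\tableofcontents

\section{Introduction}

Let $Y$ be the blow-up of a smooth projective variety $X$ along a smooth subvariety $Z$ of codimension $r$, or the projectivization of a vector bundle on $X$. How is the enumerative geometry of $Y$ related to that of $X$? These are the two questions to which Manolache \cite{m} applied virtual pull-backs. She compared genus zero virtual classes under hypotheses which reduce the problem to a homogeneous space. Other comparisons under positivity hypotheses are due to Gathmann \cite{ga}, Lai \cite{lai} and, recently, Lee and Yun \cite{ly}.

In general one cannot expect an equality of invariants. The answer in genus zero was found by Iritani \cite{i} and by Iritani and Koto \cite{ik}: after a change of variables, the quantum cohomology of $Y$ is a direct sum of copies of those of $X$ and $Z$. This is the basis of the birational invariants of \cite{kkpy}.

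In this paper we treat the same questions for virtual structure sheaves, that is, for the quantum K-theory of Givental \cite{g1} and Lee \cite{lee}. For a blow-up, let $y$ be the Novikov variable of a line in a fiber. Our main result, Theorem \ref{main}, has two parts. The first is an isomorphism of big quantum K-rings
$$QK(Y)\simeq QK(X)\oplus QK(Z)^{\oplus(r-1)},$$
after inverting a root of $y$ and changing variables, together with an isomorphism of quantum connections at $q=1$. The second concerns the $q$-difference module of $Y$, which is defined over $\Z$. We show that, without inverting any prime, it splits over the cyclotomic completion
$$\varprojlim_{m,N}\ \Z((y))[[Q]][q]/(q^m-1)^N$$
into a part coming from $X$ and a part coming from $Z$. We identify both parts at every root of unity. The completion cannot be avoided: already for the blow-up of $\pp^2$ at a point there is no splitting over $\Q(q)((y))[[Q]]$.

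The proofs rely on \cite{i}, \cite{ik} and on the Hirzebruch--Riemann--Roch theorem of Givental and Tonita \cite{gt}. The comparison of the two quantum products in Proposition \ref{compare} is implicit in \cite{gt}. These theorems cannot be composed as statements about formal power series, since both changes of variables have nonzero constant terms and the one in \cite{i} has poles at $y=0$. We deal with this by a finiteness property of K-theoretic invariants, and by completing the series of \cite{i} in the opposite direction.

The integral splitting is built from the powers of a $q$-difference operator at roots of unity. These are the curvatures of Di Vizio \cite{dv}; in the K-theory of quasimaps they were studied by Koroteev and Smirnov \cite{ks} and by Bai and Lee \cite{bl}. The completion is Habiro's \cite{h}, and the idea of gluing expansions at different roots of unity is central in \cite{gswz}.

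We should say what is not proved. We work in genus zero. The two summands are constructed over $\Z$, but they are identified with the theories of $X$ and $Z$ only over $\C$, and the change of variables is given by a recursion rather than by a closed formula.

In Section 2 we state the results that we use. In Section 3 we construct the change of variables, and in Section 4 we show how it transports decompositions and prove a splitting criterion. Section 5 contains the applications to blow-ups and projective bundles.

\paragraph{Notation and conventions.}
Varieties are smooth, connected and projective over $\C$. For a variety $F$ we write $H(F)$ for its even cohomology with complex coefficients and $K(F)$ for $K^0_{top}(F)$ modulo torsion. We identify $K(F)\otimes\C$ with $H(F)$ by the Chern character. We fix a basis $\phi_a\in H^{2\delta_a}(F)$ with $\phi_0=1$, and write $t=\sum t_a\phi_a$ and $\tau=\sum\tau_a\phi_a$. A coordinate is called \emph{low} if $\delta_a\leq1$ and \emph{high} otherwise.

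Curve classes are taken modulo torsion, and $\Lambda_F$ is the Novikov ring of series $\sum c_\beta Q^\beta$ with $\beta$ effective and $c_\beta\in\C$. It is filtered by the degree with respect to an ample class, and ``$Q$-adic'' refers to this filtration. For $p\in H^2(F)$ we put $\partial_pQ^\beta=(p\cdot\beta)Q^\beta$. Functions of $q=e^z$ are expanded in $z$ separately for each monomial in $Q$ and $t$.

\section{Preliminaries}

\subsection{Background}

\paragraph{Quantum cohomology.}
Let $*$ be the big quantum product of $F$ at $\tau$. We define $S^H=S^H(\tau,z)$ by
$$\int_FS^Ha\cup b=\int_Fa\cup b+\sum_{(n,\beta)\neq(0,0)}\frac{Q^\beta}{n!}\Big\langle a,\tau,\dots,\tau,\frac{b}{-z-\psi}\Big\rangle_{0,n+2,\beta}.$$
Then $S^H=e^{-\tau/z}$ at $Q=0$, $S^H1=1-\tau/z+O(z^{-2})$, and
\begin{equation}\label{dh}
(S^H)^{-1}\circ z\partial_{\tau_a}\circ S^H=z\partial_{\tau_a}-\phi_a*,\qquad (S^H)^{-1}\circ(z\partial_p-p)\circ S^H=z\partial_p-p*.
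\end{equation}
We denote by $\cM^H(F)$ the module $H(F)\otimes\Lambda_F[[\tau]][[z]]$ with these operators.

\paragraph{Quantum K-theory.}
The K-theoretic invariants are
$$\langle a_1L^{k_1},\dots,a_nL^{k_n}\rangle^K_{0,n,\beta}=\chi\Big(F^n,\ ev_*\big(\cO^{\mathrm{virt}}\otimes\textstyle\bigotimes_iL_i^{k_i}\big)\otimes(a_1\boxtimes\dots\boxtimes a_n)\Big),$$
where $L_i$ are the cotangent lines on $\overline{M}_{0,n}(F,\beta)$. They define a commutative associative product $\bullet$ with unit $1$ on $QK(F)=H(F)\otimes\Lambda_F[[t]]$, see \cite{g1}, \cite{lee}. At $t=0$ it is defined on $K(F)$ with integer coefficients; this is the \emph{small} quantum K-ring. We define $S^K=S^K(t,q)$ by
$$\chi(S^Ka\otimes b)=\chi(a\otimes b)+\sum_{(n,\beta)\neq(0,0)}\frac{Q^\beta}{n!}\Big\langle a,t,\dots,t,\frac{b}{1-qL}\Big\rangle^K_{0,n+2,\beta}.$$
Its coefficients are rational functions of $q$. We have $S^K=e^{t/(1-q)}$ at $Q=0$, and
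\begin{equation}\label{qde}
(1-q)\,\partial_{t_a}S^K=S^K\circ(\phi_a\bullet).
\end{equation}
For a line bundle $P$ with $c_1(P)=p$, the \emph{shift operator} is
$$A_P=(S^K)^{-1}\circ P^{-1}q^{\partial_p}\circ S^K.$$
By \cite{gt} and \cite[Section 2]{imt}, it is the composition of $q^{\partial_p}$ with a matrix whose coefficients, as a series in $Q$ and $t$, are Laurent polynomials in $q$. At $t=0$ these have integer coefficients in a basis of $K(F)$, because the expansion of $S^K(0,q)$ at $q=0$ does. The shift operators commute with each other. At $t=0$ they define the \emph{$q$-difference module} of $F$.

Putting $q=e^z$, we also consider
$$D_a=(S^K)^{-1}\circ z\partial_{t_a}\circ S^K,\qquad D_p=(S^K)^{-1}\circ(z\partial_p-p)\circ S^K.$$
Thus $A_P=\exp D_p$, and $D_a$ reduces to $-\phi_a\bullet$ at $z=0$. We will see that $D_p$ has no pole at $z=0$ either. We denote by $\cM^K(F)$ the module $H(F)\otimes\Lambda_F[[t]][[z]]$ with the operators $D_a$ and $D_p$.

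\subsection{The theorem of Givental and Tonita}

Let $\Psi^d$ be the Adams operation, which acts on $H^{2k}(F)$ by $d^k$.

\begin{theorem}[Givental--Tonita]\label{hrr}
(i) There are a class $\theta^\circ\in H^{\geq4}(F)$, a unit $\Delta\in H(F)[[z]]$ and a series $\theta\in H(F)\otimes\Lambda_F[[t]]$ with constant term $\theta^\circ$ such that
$$U:=\big(e^{\theta^\circ/z}\Delta\,S^H(\theta,z)\big)^{-1}S^K(t,e^z)$$
has no pole at $z=0$.

(ii) For a primitive $d$-th root of unity $\zeta$ there is a unit $\Delta_\zeta\in H(F)[[z]]$ such that
$$U_\zeta:=\big(\Delta_\zeta\,\Psi^d\,S^K(0,e^{d^2z})|_{Q\mapsto Q^d}\big)^{-1}S^K(0,\zeta e^z)$$
has no pole at $z=0$.
\end{theorem}

\begin{remark}\label{translate}
In \cite{gt} this is the necessity part of the adelic characterization of the function $J=(1-q)S^K1$, whose derivatives $\partial_{t_a}J$ are the columns of $S^K$. The expansion of $J$ at $q=1$ lies on the cone of fake quantum K-theory. By Coates and Givental \cite{cg}, that cone is the cohomological one multiplied by an Euler--Maclaurin series $e^{\theta^\circ/z}\Delta$, where $\theta^\circ$ is a combination of the $ch_l(T_F)$ with $l\geq2$. The tangent spaces of the cohomological cone are spanned by the columns of the matrices $S^H(\theta,z)$, see \cite{g2}. Differentiating $J$ therefore gives (i).

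At $Q=t=0$ we have $U=\Delta^{-1}$, so $U$ is invertible and the columns of $S^K$ are a basis of the tangent space. The condition of \cite{gt} at $\zeta$ says that the expansion of $J$ lies in a twist of the image under $\Psi^d$ of this tangent space at $t=0$. Differentiating gives (ii). The matrix $U_\zeta$ is invertible, since it is so at $Q=0$.
\end{remark}

\subsection{Decompositions in cohomology}

\begin{setting}\label{set}
Let $r\geq2$. We consider $\pi:Y\to X$, a $\pi$-ample line bundle $P$ with $e=c_1(P)$, an integer $\nu$, and varieties $F_i$ with maps $\rho_i$ of Novikov variables, in one of two cases. From now on $Q$ denotes the Novikov variable of $X$ whenever $Y$ is involved.

(B) $Y$ is the blow-up along $\iota:Z\hookrightarrow X$ of codimension $r$, with exceptional divisor $E$. Here $P=\cO(-E)$ and $\nu=r-1$. We take $F_0=X$ with $\rho_0(Q^\beta)=Q^\beta$, and $F_1=\dots=F_\nu=Z$ with $\rho_i(Q_Z^\beta)=Q^{\iota_*\beta}y^{-c_1(N_{Z/X})\cdot\beta/\nu}$.

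(P) $Y$ is the bundle of lines in a vector bundle $V$ of rank $r$, twisted so that $V^\vee$ is globally generated. Here $P=\cO(1)$ and $\nu=r$. We take $F_1=\dots=F_\nu=X$ with $\rho_i(Q^\beta)=Q^\beta y^{-c_1(V)\cdot\beta/\nu}$.

In both cases we put $Q_Y^\beta=Q^{\pi_*\beta}y^{e\cdot\beta}$, so that $\partial_e=y\partial_y$. With $t$ the coordinates on $H(Y)$, let
$$R=\C((y^{1/2\nu}))[[Q,t]].$$
Since $P$ is $\pi$-ample, $\Lambda_Y[[t]]$ is a subring of $R$, and its image modulo $(Q,t)$ is $\C[[y]]$.
\end{setting}

Give $z$, $y$ and the coordinates $\tau_a$ on $H(Y)$ the degrees $1$, $\nu$ and $1-\delta_a$, and grade $Q$ so that $\deg Q_Y^\beta=c_1(Y)\cdot\beta$. A \emph{homogeneous series} is a formal linear combination of monomials $Q^\beta\tau^\alpha z^jy^k$ of one and the same degree, with $j\geq0$ and $k\in\frac1{2\nu}\Z$. Note that $k$ is determined by $\beta$, $\alpha$ and $j$.

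\begin{theorem}[Iritani \cite{i}, Iritani--Koto \cite{ik}]\label{coh}
There are $\sigma_i=\sum_a\sigma_{i,a}\phi_a$ with values in $H(F_i)$, where $\sigma_{i,a}$ is a homogeneous series of degree $1-\delta_a$, and a matrix $\Xi:H(Y)\to\bigoplus_iH(F_i)$ of homogeneous series, with the following properties.

(i) Both $\Xi$ and the Jacobian matrix $\partial\sigma/\partial\tau$ have inverses whose entries are homogeneous series.

(ii) $\Xi$ transforms the operators (\ref{dh}) of $Y$ into the direct sum of the pull-backs of those of the $F_i$ along $(\rho_i,\sigma_i)$.

(iii) For $i\geq1$ and $Q=\tau=0$ we have $\sigma_{i,0}=\nu c_iy^{1/\nu}$, where $c_1,\dots,c_\nu$ are the roots of a polynomial $T^\nu\pm1$.
\end{theorem}

This is the restriction of the decomposition theorems of those papers to even cohomology, with $z$ replaced by $-z$. Applying (ii) to the direction $\tau_0$, we see that $\Xi$ and $\sigma_i-\tau_0$ are independent of $\tau_0$.

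\section{Construction}

\subsection{Comparison of the two products}

\begin{proposition}\label{compare}
We have $\theta=\theta^\circ+t$ at $Q=0$. The matrix $U$ is an isomorphism from $\cM^K(F)$ to the pull-back of $\cM^H(F)$ along $\tau=\theta(t)$. The map $\phi_a\mapsto\partial_{t_a}\theta$ is an isomorphism of algebras from $QK(F)$ to the quantum cohomology of $F$ at $\theta$.
\end{proposition}

\begin{proof}
At $Q=0$ we have
\begin{equation}\label{uzero}
U=\Delta^{-1}\exp\Big(\frac{\theta-\theta^\circ-t}{z}\Big)\exp\Big(t\Big(\frac1{1-e^z}+\frac1z\Big)\Big).
\end{equation}
The first and last factors are units without poles. So the middle factor has no pole, which gives the first claim.

Multiplication by $e^{\theta^\circ/z}\Delta$ commutes with $\partial_{t_a}$ and with $z\partial_p-p$. By (\ref{dh}) and the chain rule,
\begin{equation}\label{gauge}
UD_aU^{-1}=z\partial_{t_a}-(\partial_{t_a}\theta)*,\qquad UD_pU^{-1}=z\partial_p-(p+\partial_p\theta)*.
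\end{equation}
This is the second claim. At $z=0$, the first equation says that conjugation by $U|_{z=0}$ takes $\phi_a\bullet$ to $(\partial_{t_a}\theta)*$. An algebra with unit acts faithfully on itself, so $\phi_a\mapsto\partial_{t_a}\theta$ is a homomorphism. It is the identity at $Q=0$, hence bijective.
\end{proof}

\subsection{Points with poles}

We will have to evaluate $\theta$ and $U$ at points whose high coordinates are not small.

\begin{definition}
A series in $Q$ and $t$ is \emph{tame} if, for every $\beta$, the coefficient of $Q^\beta$ has bounded degree in the high coordinates. If the series also depends on $z$, we require a bound independent of the power of $z$. We denote by $\cA_F\subset\Lambda_F[[t]]$ the ring of tame series.
\end{definition}

By the string, divisor and dimension axioms, the coefficient of $Q^\beta$ in a structure constant of $*$ is a polynomial in the high coordinates times the exponential of a linear form in the low ones. So the structure constants of $*$ are tame. In K-theory there is no dimension axiom, but the actual dimension of the moduli spaces serves as a substitute.

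\begin{lemma}\label{tame}
The series $S^K$, $\theta$, $U$ and $U^{-1}$ are tame. So are the structure constants of $\bullet$ and the matrices of $D_a$ and $D_p$.
\end{lemma}

\begin{proof}
\textit{Step 1.} We begin with $S^K$. By (\ref{qde}) it depends on $t_0$ only through the factor $e^{t_0/(1-q)}$, so we may take $t_0=0$. The term with $\beta=0$ is then polynomial in $t$, since $t$ is nilpotent in $H(F)$.

Let $\beta\neq0$ and let $d(\beta)$ be the dimension of the coarse space of $\overline{M}_{0,2}(F,\beta)$. The forgetful maps have one-dimensional fibers. Hence $ev_*(\cO^{\mathrm{virt}}\otimes L^k)$ is supported on a subset of $F^{n+2}$ of dimension at most $d(\beta)+n$, and so is its Chern character. By Riemann--Roch on $F^{n+2}$,
$$\langle a,\phi_{a_1},\dots,\phi_{a_n},bL^k\rangle^K_{0,n+2,\beta}=0\qquad\text{if}\quad\sum_j\delta_{a_j}>d(\beta)+n.$$
All the $\delta_{a_j}$ are at least $1$, so a nonzero invariant has at most $d(\beta)$ high insertions among the $\phi_{a_j}$.

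\textit{Step 2.} Put $G=e^{t/z}\Delta^{-1}S^K$, which is tame by Step 1. We have
$$G=G^-U,\qquad G^-:=e^{(\theta^\circ+t)/z}S^H(\theta,z)=1+O(z^{-1}).$$
Let a subscript $\beta$ indicate the coefficient of $Q^\beta$. By Proposition \ref{compare}, $G^-_0=1$. By (\ref{uzero}), $U_0$ and $U_0^{-1}$ have degree at most $\dim F$ in the high coordinates. For $\beta\neq0$,
$$G^-_\beta+U_\beta U_0^{-1}=\Big(G_\beta-\sum_{\substack{\beta_1+\beta_2=\beta\\ \beta_1,\beta_2\neq0}}G^-_{\beta_1}U_{\beta_2}\Big)U_0^{-1}.$$
The two terms on the left are the polar part and the regular part in $z$ of the right hand side. By induction on the degree of $\beta$, they have bounded degree in the high coordinates. Thus $G^-$ and $U$ are tame. So is $\theta$, because $G^-1=1-(\theta-\theta^\circ-t)/z+O(z^{-2})$.

Finally, $U$ and $S^K$ have tame inverses at $Q=0$, and therefore have tame inverses. The last assertion follows from the definitions and (\ref{qde}).
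\end{proof}

\begin{definition}
Let $F=F_i$ be as in Setting \ref{set}, and let $\rho$ be $\rho_i$ multiplied by a character $H_2(F,\Z)\to\C^*$. An element of $R$ is \emph{small} if its value at $Q=t=0$ has positive order in $y$. A point $u\in H(F)\otimes R$ is \emph{admissible} if its low coordinates are small. Its high coordinates are arbitrary.
\end{definition}

We give $R$ the topology of $y$-adic convergence of the coefficient of each monomial in $Q$ and $t$. Power series in small elements converge. Moreover, $\rho$ sends a nonzero effective class to a monomial of positive degree in $Q$, and only finitely many classes to each degree. So evaluation at $(\rho,u)$ is a ring homomorphism $\cA_F\to R$, compatible with the chain rule.

By Lemma \ref{tame} we obtain an $R$-algebra $QK(F)_{\rho,u}$ and an $R[[z]]$-module $\cM^K(F)_{\rho,u}$. The latter carries the pulled back operators, one for each of the derivations $\partial_{t_a}$ and $\partial_p$, $p\in H^2(Y)$, of $R$. We define $\cM^H(F)_{\rho,u}$ in the same way.

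\begin{lemma}\label{invert}
For every admissible $v$ there is a unique admissible $u$ with $\theta(\rho,u)=v$. We have $\cM^K(F)_{\rho,u}\simeq\cM^H(F)_{\rho,v}$.
\end{lemma}

\begin{proof}
The equation reads
$$u=v-\theta^\circ-\sum_{\beta\neq0}\rho(Q_F^\beta)\,\theta_\beta(u).$$
Since $\theta^\circ$ has no low components, the right hand side takes admissible points to admissible points. It is a contraction for the $Q$-adic filtration, and so has a unique fixed point. The isomorphism is obtained by evaluating $U$ and (\ref{gauge}) at $(\rho,u)$.
\end{proof}

\section{Basic properties}

\subsection{Transport of decompositions}

We work in Setting \ref{set} and write $\theta^Y$ for the series of Theorem \ref{hrr} for $Y$. The series of Theorem \ref{coh} are usually regarded as Laurent series in $y^{-1}$. After the substitution $\tau=\theta^Y$ we will regard them as Laurent series in $y$.

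\begin{lemma}\label{subst}
The substitution $\tau=\theta^Y$ converges in $R[[z]]$ for every homogeneous series independent of $\tau_0$. It is compatible with products and with the chain rule. Moreover, there are constant classes $h_i\in H^2(F_i)$ such that the points $v_i:=\sigma_i(\theta^Y)-h_i$ are admissible.
\end{lemma}

\begin{proof}
Fix a monomial in $Q$, $t$ and $z$. Only finitely many pairs $(\beta,j)$ occur among the terms $Q^\beta\tau^\alpha z^jy^k$ that contribute to its coefficient. For these terms homogeneity gives
$$\nu k=\sum_a\alpha_a(\delta_a-1)+O(1).$$
Write each coordinate of $\theta^Y$ as an element of $\C[[y]]$ plus an element of $R$ that vanishes at $Q=t=0$. In a contribution of $(\theta^Y)^\alpha$ to our monomial, the second summand is chosen a bounded number of times, and this lowers the order in $y$ by a bounded amount. For a low coordinate the first summand is divisible by $y$, because $\theta^\circ$ has no low components. Hence the contribution has order at least $|\alpha|/\nu-O(1)$ in $y$. This proves convergence, and allows us to multiply and differentiate term by term.

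Now put $Q=t=0$. The terms of $\sigma_{i,0}-\tau_0$ have $\nu k=1+\sum\alpha_a(\delta_a-1)>0$, so $\sigma_{i,0}(\theta^Y)$ is small. The terms of the $H^2$-component of $\sigma_i$ have $\nu k=\sum\alpha_a(\delta_a-1)$. The one with $\alpha=0$ is a constant, which we call $h_i$. Any other term either contains a high coordinate, and then $k>0$, or consists of low coordinates, and then it becomes divisible by $y$.
\end{proof}

Put $\rho_i'(Q_{F_i}^\beta)=e^{h_i\cdot\beta}\rho_i(Q_{F_i}^\beta)$. Let $u_i$ be the admissible point associated by Lemma \ref{invert} to $\rho_i'$ and $v_i$.

\begin{theorem}\label{transport}
There is an isomorphism of $R[[z]]$-modules
$$\cM^K(Y)\otimes R[[z]]\simeq\bigoplus_i\cM^K(F_i)_{\rho_i',u_i}$$
that commutes with all the operators $D_a$ and $D_p$. The Jacobian matrix of $t\mapsto(u_i)_i$ is invertible over $R$, and it defines an isomorphism of $R$-algebras
$$QK(Y)\otimes R\simeq\bigoplus_iQK(F_i)_{\rho_i',u_i},\qquad\phi_a\mapsto(\partial_{t_a}u_i)_i.$$
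\end{theorem}

\begin{proof}
By Proposition \ref{compare}, $\cM^K(Y)$ is isomorphic to the pull-back of $\cM^H(Y)$ along $\theta^Y$. By Lemma \ref{subst} we can substitute $\tau=\theta^Y$ in $\Xi$, in its inverse, and in the identities of Theorem \ref{coh} (ii). The divisor equation allows us to move the constants $h_i$ into the Novikov variables. This identifies the pull-back with $\bigoplus_i\cM^H(F_i)_{\rho_i',v_i}$, and Lemma \ref{invert} gives the first isomorphism.

The Jacobian matrix is the product of three invertible matrices: the Jacobian of $\theta^Y$, the Jacobian of $\sigma$ evaluated at $\theta^Y$, and the inverse of the direct sum of the Jacobians of the $\theta^{F_i}$ at $(\rho_i',u_i)$. At $z=0$ the first isomorphism conjugates $\phi_a\bullet$ into $\bigoplus_i(\partial_{t_a}u_i)\bullet$. We conclude as in Proposition \ref{compare}.
\end{proof}

\subsection{Roots of unity}

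In the rest of this section $t=0$. Write $D_p=z\partial_p+B_p(z,Q)$. For a root of unity $\zeta$, let $D_p^\zeta$ be the operator $(S^K)^{-1}\circ(z\partial_p-p)\circ S^K$ expanded at $q=\zeta e^z$.

\begin{lemma}\label{roots}
Let $F$ be any variety and let $\zeta$ have order $d$. Then
$$U_\zeta D_p^\zeta U_\zeta^{-1}=z\partial_p+\tfrac1dB_p(d^2z,Q^d).$$
In particular the linear operator $A_P^d|_{q=\zeta}$ is conjugate to the matrix obtained from $A_P|_{q=1}$ by $Q\mapsto Q^d$.
\end{lemma}

\begin{proof}
Let $S'=S^K(0,e^{d^2z})|_{Q\mapsto Q^d}$. We have $p\circ\Psi^d=\Psi^d\circ(p/d)$. Substituting $z\mapsto d^2z$ and $Q\mapsto Q^d$ in $z\partial_pS^K-pS^K=S^KB_p$ and dividing by $d$, we get
$$z\partial_pS'-\tfrac1dpS'=\tfrac1dS'B_p(d^2z,Q^d).$$
This gives the formula. As $\zeta^d=1$, we have $P^{-d}q^{d\partial_p}=\exp(d(z\partial_p-p))$ at $q=\zeta e^z$, so $A_P^d=\exp(dD_p^\zeta)$. By Theorem \ref{hrr} (ii) and Remark \ref{translate} we may set $z=0$. We find that $A_P^d|_{q=\zeta}$ is conjugate to $\exp B_p(0,Q^d)$.
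\end{proof}

We call the module with operators $z\partial_p+\frac1dB_p(d^2z,Q^d)$ the \emph{$d$-th Adams twist} of the module with operators $z\partial_p+B_p$. In Setting \ref{set} the substitution includes $y^k\mapsto y^{dk}$. The same substitution in an isomorphism of modules gives an isomorphism of their twists.

\subsection{A splitting criterion}

In Setting \ref{set}, put $R_\Z=\Z((y))[[Q]]$ and
$$\widehat R=\varprojlim_{m,N}R_\Z[q]/(q^m-1)^N,\qquad\widehat M=K(Y)\otimes\widehat R,$$
where the integers $m$ are ordered by divisibility. Since $\Z[q]/(q^m-1)^N$ is finite and free over $\Z$, each term of the limit equals $(\Z[q]/(q^m-1)^N)((y))[[Q]]$. So the shift operators act on $\widehat M$. We write $A$ for the shift operator of the line bundle $P$ of Setting \ref{set}. It commutes with $Q$ and satisfies $Ay=qyA$.

\begin{proposition}\label{split}
Suppose that at $q=1$ and $Q=0$ the characteristic polynomial of $1-A$ is $T^ag(T)$, where $g(0)$ is a unit of $\Z((y))$. Then there is a canonical decomposition of $\widehat R$-modules $\widehat M=\widehat M'\oplus\widehat M''$, stable under all shift operators, in which $\widehat M'$ has rank $a$. At a root of unity of order $d$ and at $Q=0$, the operator $1-A^d$ is nilpotent on the first summand and invertible on the second.
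\end{proposition}

\begin{proof}
Consider the operators
$$C_m=\prod_{k=0}^{m-1}(1-q^kA).$$

\textit{Step 1.} We first work modulo $q^m-1$. Then $C_m$ is unchanged by $A\mapsto qA$. So it commutes with $y$, and it is linear over $R_\Z[q]/(q^m-1)$. At a root of unity of order $d\mid m$ it becomes $(1-A^d)^{m/d}$. By Lemma \ref{roots}, its characteristic polynomial there, at $Q=0$, is $T^a$ times a polynomial with constant term $\pm\,(g(0)|_{y\mapsto y^d})^{m/d}$.

The ring $(\Z[q]/(q^m-1))((y))$ embeds in $\prod_{d\mid m}\Z[\zeta_d]((y))$. This extension is finite, so an element that becomes a unit in it is already a unit. Hence at $Q=0$ the characteristic polynomial of $C_m$ is $T^ag_m(T)$ with $g_m(0)$ a unit. The two factors generate the unit ideal, and by Hensel's lemma the factorization lifts to $R_\Z[q]/(q^m-1)$. The module is therefore the direct sum of a submodule of rank $a$ on which $C_m$ is $Q$-adically nilpotent and a submodule on which $C_m$ is invertible.

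\textit{Step 2.} Let $M$ be the quotient of $K(Y)\otimes R_\Z[q]/(q^m-1)^N$ by the terms of degree at least $N$ in $Q$. On $M$ the operator $C=C_m$ is in general only additive. The powers of $q^m-1$ give a finite filtration of $M$. By Step 1, each graded piece maps onto its localization at $C$, with kernel killed by a power of $C$. Localization is exact, so the same holds for $M$. It follows that for $n\gg0$
\begin{equation}\label{fitting}
M=\ker C^n\oplus C^nM,
\end{equation}
that the summands do not depend on $n$, and that $C$ is bijective on the second.

We claim that the summands are submodules. Let $\mathcal{D}$ be the ring of operators on $M$ generated by the scalars and $A$. By Step 1, $[C,\mathcal{D}]\subset(q^m-1)\mathcal{D}$, so $(\mathrm{ad}\,C)^N=0$ on $\mathcal{D}$. For a scalar $f$, the binomial formula now gives
$$C^{n+N}f\in\mathcal{D}\,C^n,\qquad fC^{n+N}\in C^n\mathcal{D}.$$
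Thus $f$ preserves both summands. So do the shift operators, since they commute with $C$.

\textit{Step 3.} The decompositions (\ref{fitting}) are compatible with a change of $N$. If $m\mid m'$, then on $M$ the operators $C_{m'}$ and $C_m^{m'/m}$ commute and are congruent modulo the nilpotent element $q^m-1$. They therefore define the same decomposition. Passing to the limit we get the decomposition of $\widehat M$. Its remaining properties follow from Step 1 with $m=d$.
\end{proof}

\begin{remark}
The more obvious operator $1-A^m$ is also linear modulo $q^m-1$, but it would force us to invert $m$. In our application, at $q=1$ its nonzero eigenvalues have $m$ times the leading coefficients of those of $1-A$.
\end{remark}

\section{Applications}

\subsection{Preliminaries}

To apply Proposition \ref{split} we need the eigenvalues of $A$.

\begin{lemma}\label{eigen}
At $q=1$ and $Q=t=0$, the operator $1-A$ has a single eigenvalue on each summand of Theorem \ref{transport}. For $i\geq1$ this eigenvalue is $c_iy^{1/\nu}$ plus terms of higher order in $y$. In case (B), for $i=0$, it is zero.
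\end{lemma}

\begin{proof}
We set $Q=t=0$ throughout. The quantum product of $F_i$ is then the cup product. On the $i$-th summand, $D_e|_{z=0}$ is therefore conjugate to multiplication by a class whose $H^0$-component is $-y\partial_yv_{i,0}$. So $A=\exp D_e$ has the single eigenvalue $\exp(-y\partial_yv_{i,0})$. By Theorem \ref{coh} (iii) and the proof of Lemma \ref{subst},
$$v_{i,0}=\theta^Y_0+\nu c_iy^{1/\nu}+(\text{terms of order}>1/\nu)\qquad(i\geq1),$$
where $\theta^Y_0\in y\C[[y]]$ is the $H^0$-component of $\theta^Y$. In case (P) we have $\nu\geq2$ and we are done.

In case (B), every nonconstant stable map contracted by $\pi$ has its image in $E$. The terms with $\beta\neq0$ in $S^K$ and $S^H$ thus take values in $H^{>0}(Y)$. On the quotient $H^0(Y)$, the operator $S^K$ acts by $1$ and $S^H(\theta^Y,z)$ acts by $e^{-\theta_0^Y/z}$. Since $U$ has no pole, $\theta_0^Y=0$, which proves the claim for $i\geq1$. It also follows that $A$ acts by $1$ on this quotient at $q=1$. So $0$ is an eigenvalue of $1-A$, and it can only come from the summand with $i=0$.
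\end{proof}

\subsection{Blow-ups}

\begin{theorem}\label{main}
Let $Y$ be the blow-up of a smooth projective variety $X$ along a smooth subvariety $Z$ of codimension $r\geq2$.

(i) There is a change of variables $t\mapsto(u_0,\dots,u_{r-1})$ over $R$, with invertible Jacobian, which induces an isomorphism of algebras
$$QK(Y)\otimes R\simeq QK(X)_{\rho_0',u_0}\oplus\bigoplus_{i=1}^{r-1}QK(Z)_{\rho_i',u_i}.$$
The module $\cM^K(Y)\otimes R[[z]]$ decomposes in the same way.

(ii) Over $\widehat R$, the $q$-difference module of $Y$ is a direct sum $\widehat M_X\oplus\widehat M_Z$ of $q$-difference modules of ranks $\dim H(X)$ and $(r-1)\dim H(Z)$. At $q=1$ this is a decomposition of the small quantum K-ring of $Y$ into a product of two algebras over $\Z((y))[[Q]]$.

(iii) Let $\zeta$ be a root of unity of order $d$. Expand at $q=\zeta e^z$ and extend scalars to $\C((y^{1/2\nu}))[[Q]][[z]]$. Then $\widehat M_X$ and $\widehat M_Z$ are stable under the operators $D_p^\zeta$, and they are isomorphic to the $d$-th Adams twists of
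$$\cM^K(X)_{\rho_0',u_0}\big|_{t=0}\qquad\text{and}\qquad\bigoplus_{i=1}^{r-1}\cM^K(Z)_{\rho_i',u_i}\big|_{t=0}.$$
\end{theorem}

\begin{proof}
(i) This is Theorem \ref{transport} in case (B).

(ii) Let $a=\dim H(X)$ and $b=\dim H(Z)$. At $q=1$ and $Q=t=0$ the characteristic polynomial of $1-A$ has coefficients in $\Z[[y]]$. By Lemma \ref{eigen} it equals $T^ag(T)$, where the leading term of $g(0)$ is
$$\pm\prod_{i=1}^\nu\big(c_iy^{1/\nu}\big)^b=\pm y^b.$$
So $g(0)$ is a unit of $\Z((y))$, and Proposition \ref{split} applies. We put $\widehat M_X=\widehat M'$ and $\widehat M_Z=\widehat M''$.

Before $t$ is set to zero, $A$ commutes with the $D_a$. Hence $A|_{q=1}$ commutes with quantum multiplication. By Step 1 of Proposition \ref{split} with $m=1$, the two summands at $q=1$ are kernels of polynomials in $A|_{q=1}$, so they are ideals.

(iii) By Lemma \ref{roots} and part (i), the expansion at $\zeta$ is the direct sum of the two Adams twists in the statement. Both are stable under $A^d=\exp(dD_e^\zeta)$. By Lemma \ref{eigen}, modulo $z$ and $Q$ the operator $1-A^d$ is nilpotent on the first and invertible on the second. By Proposition \ref{split}, the expansions of $\widehat M_X$ and $\widehat M_Z$ have the same properties. Modulo any power of $z$ and any step of the $Q$-adic filtration, these properties determine the two summands as the kernel and the image of a high power of $1-A^d$. So the two decompositions agree.
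\end{proof}

\begin{example}
Part (ii) fails for generic $q$. Let $Y$ be the blow-up of $\pp^2$ at a point, and let $\Pi$ be an endomorphism of $K(Y)\otimes\Q(q)((y))[[Q]]$ commuting with the shift operators. Write
$$S^K\,\Pi\,(S^K)^{-1}=\sum_{\beta\in H_2(Y,\Z)}\Pi_\beta Q_Y^\beta.$$
For every line bundle $P'$, with first Chern class $p'$, we get $q^{p'\cdot\beta}\Pi_\beta=P'\Pi_\beta P'^{-1}$. Conjugation by $P'$ is unipotent, so $\Pi_\beta=0$ for $\beta\neq0$. Line bundles generate $K(Y)$, so $\Pi_0$ is multiplication by an element of the local ring $K(Y)\otimes\Q(q)$. The only idempotents are therefore $0$ and $1$.
\end{example}

\subsection{Projective bundles}

\begin{theorem}\label{proj}
Let $V$ be a vector bundle of rank $r\geq2$ on a smooth projective variety $X$, not necessarily split, and let $Y=\pp_X(V)$. There is a change of variables $t\mapsto(u_1,\dots,u_r)$ over $R$, with invertible Jacobian, which induces an isomorphism of algebras
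$$QK(Y)\otimes R\simeq\bigoplus_{i=1}^rQK(X)_{\rho_i',u_i}.$$
The module $\cM^K(Y)\otimes R[[z]]$ decomposes in the same way.
\end{theorem}

\begin{proof}
Twisting $V$ by a line bundle does not change $Y$, so this is Theorem \ref{transport} in case (P).
\end{proof}

To separate the summands with $i\geq1$ from one another, it suffices to invert $\nu$ and adjoin roots.

\begin{corollary}
In both cases of Setting \ref{set}, the idempotents of all the summands of the small quantum K-ring of $Y$ are defined over $\Z[1/\nu,e^{\pi\sqrt{-1}/\nu}]((y^{1/\nu}))[[Q]]$.
\end{corollary}

\begin{proof}
Consider $y^{-1/\nu}(1-A)$ at $q=1$ and $t=0$. By Lemma \ref{eigen}, at $Q=0$ its characteristic polynomial has coefficients in $\Z[[y^{1/\nu}]]$. Modulo $y^{1/\nu}$ it is a product of powers of $T$ and of the $T-c_i$. The $c_i$ and their differences are units in $\Z[1/\nu,e^{\pi\sqrt{-1}/\nu}]$. We apply Hensel's lemma, first in $y^{1/\nu}$ and then in $Q$, to lift this factorization to one into pairwise comaximal factors. The corresponding projectors are those onto the summands, and their values at $1$ are the required idempotents.
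\end{proof}

\begin{thebibliography}{99}
\bibitem{bl} S. Bai, J. H. Lee, \emph{Quantum Adams operations in quasimap K-theory}, arXiv:2510.09335.
\bibitem{cg} T. Coates, A. Givental, \emph{Quantum cobordisms and formal group laws}, in: The Unity of Mathematics, Progr. Math. 244, Birkh\"auser, 2006.
\bibitem{dv} L. Di Vizio, \emph{Arithmetic theory of $q$-difference equations}, Invent. Math. 150 (2002).
\bibitem{gswz} S. Garoufalidis, P. Scholze, C. Wheeler, D. Zagier, \emph{The Habiro ring of a number field}, arXiv:2412.04241.
\bibitem{ga} A. Gathmann, \emph{Gromov--Witten invariants of blow-ups}, J. Algebraic Geom. 10 (2001).
\bibitem{g1} A. Givental, \emph{On the WDVV equation in quantum K-theory}, Michigan Math. J. 48 (2000).
\bibitem{g2} A. Givental, \emph{Symplectic geometry of Frobenius structures}, in: Frobenius Manifolds, Aspects Math. E36, Vieweg, 2004.
\bibitem{gt} A. Givental, V. Tonita, \emph{The Hirzebruch--Riemann--Roch theorem in true genus-0 quantum K-theory}, in: Symplectic, Poisson, and Noncommutative Geometry, MSRI Publ. 62, 2014; arXiv:1106.3136.
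\bibitem{h} K. Habiro, \emph{Cyclotomic completions of polynomial rings}, Publ. Res. Inst. Math. Sci. 40 (2004).
\bibitem{i} H. Iritani, \emph{Quantum cohomology of blowups}, arXiv:2307.13555.
\bibitem{ik} H. Iritani, Y. Koto, \emph{Quantum cohomology of projective bundles}, arXiv:2307.03696.
\bibitem{imt} H. Iritani, T. Milanov, V. Tonita, \emph{Reconstruction and convergence in quantum K-theory via difference equation}, Int. Math. Res. Not. (2015).
\bibitem{kkpy} L. Katzarkov, M. Kontsevich, T. Pantev, T. Y. Yu, \emph{Birational invariants from Hodge structures and quantum multiplication}, arXiv:2508.05105.
\bibitem{ks} P. Koroteev, A. Smirnov, \emph{Quantum K-theory of quiver varieties at roots of unity}, preprint, 2024.
\bibitem{lai} H.-H. Lai, \emph{Gromov--Witten invariants of blow-ups along submanifolds with convex normal bundles}, Geom. Topol. 13 (2009).
\bibitem{ly} S. Lee, S. Yun, \emph{Blow-up formulas of Gromov--Witten invariants and virtual cycles under positivity conditions}, arXiv:2609.14553.
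\bibitem{lee} Y.-P. Lee, \emph{Quantum K-theory, I: Foundations}, Duke Math. J. 121 (2004).
\bibitem{m} C. Manolache, \emph{Virtual pull-backs}, J. Algebraic Geom. 21 (2012).
\end{thebibliography}

\end{document}
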